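# Existence for the supersonic trailing edge problem of triple-deck theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The triple-deck equations were introduced to remove the singularity of Prandtl's theory at the trailing edge of a flat plate. The resulting problem has no small parameter and, to our knowledge, has been solved only numerically. We prove that it has a solution when the outer stream is supersonic. The solution has no reversed flow, its pressure and displacement slope are continuous at the edge, and it connects Lighthill's mode upstream to Goldstein's wake downstream. The proof formally resembles the vector field method of Shen, Wang and Yang. An integral formula for a commutator turns the interaction law into a maximum principle on the plate and into an ordinary differential equation for the pressure in the wake.

**Contents.** 1. Introduction. 2. Reduction of Theorem 1.1. 3. Vector fields and the commutator $K$. 4. Maximum principle in terms of the vector fields. 5. Estimates on the plate. 6. Estimates in the wake and shooting argument. 7. Appendix.

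## 1. Introduction

At the end of a flat plate, the boundary condition for the Prandtl equation changes from no-slip to symmetry. Goldstein [10] found that the displacement then varies like $x^{1/3}$, so the normal velocity is unbounded at the edge. Stewartson [21] and Messiter [16] introduced the triple deck to remove this singularity. In a region of length $Re^{-3/8}$, the pressure $P$ is an unknown which responds to the displacement $-A$. For a supersonic outer stream the rescaled problem is

$$
\left\{\begin{aligned}
&uu_x+vu_y-u_{yy}=-P'(x),\quad u_x+v_y=0 &&\text{in } \mathbb R\times(0,\infty),\\
&u=v=0 \ \ (x<0),\qquad u_y=v=0\ \ (x>0) &&\text{on } y=0,\\
&\lim_{y\to\infty}(u-y)=A(x),\qquad P=-A',\\
&\lim_{x\to-\infty}(u-y)=0,\qquad \lim_{x\to\pm\infty}P=0 .
\end{aligned}\right.\tag{1.1}
$$

Downstream, the solution should approach Goldstein's wake $u=x^{1/3}G'(y/x^{1/3})$, where

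$$
3G'''+2GG''-G'^2=0,\qquad G(0)=G''(0)=0,\qquad G'>0,\qquad G'(\eta)-\eta\to A_G. \tag{1.2}
$$

The scaling $G\mapsto\theta G(\theta\,\cdot)$ shows that (1.2) has at most one solution and determines the constant $A_G$. Upstream, the expected decay rate is Lighthill's constant [15]

$$\kappa=(-3\mathrm{Ai}'(0))^{3/4}.$$

### 1.1. Main Result

**Theorem 1.1.** *Problem (1.1) has a solution with*
$$u\in C(\mathbb R\times[0,\infty)),\qquad P\in W^{1,1}_{loc}(\mathbb R),\qquad A\in C^1(\mathbb R).$$
*It is smooth up to $y=0$ in each of the regions $x\le0$ and $x>0$, and the equations hold in the sense of distributions across $\{x=0,\ y>0\}$. It has the following properties.*

1. *There is no reversed flow: $u>0$ for $y>0$, $u_y(x,0)>1$ for $x\le0$, and $u(x,0)\ge A(x)-A(0)>0$ for $x>0$.*
2. *$P<0$ on $\mathbb R$, and $P'<0$ on the plate.*
3. *As $x\to-\infty$, $\sup_y|u-y|=O(e^{\kappa x})$ and $P=-ce^{\kappa x}+O(e^{2\kappa x})$ for some $c>0$.*
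4. *As $x\to+\infty$, $x^{-1/3}u(x,x^{1/3}\eta)\to G'(\eta)$ locally uniformly in $\eta$. Moreover $A_G>0$ and*
$$A\sim A_Gx^{1/3},\qquad P\sim-\tfrac13A_Gx^{-2/3}.$$

In particular the displacement slope is bounded. Thus the interaction does remove Goldstein's singularity $A'\sim x^{-2/3}$ at the edge.

We do not prove uniqueness, and we do not treat the subsonic law $P=|\partial_x|A$ or the limit from the Navier–Stokes equations.

### 1.2. Methodologies of the Proof

Problem (1.1) cannot be treated as a perturbation of the Couette flow $u=y$, which violates the boundary condition in the wake by a quantity of order one. Nor is it an initial value problem, since the wake influences the flow on the plate. The pressure gradient is unknown, and nothing prevents reversed flow a priori.

Our argument formally resembles the method of Shen, Wang and Yang [19] for the three dimensional steady Prandtl equation. They differentiate along vector fields built from the stream functions and express the coefficient of a commutator by an integral formula. They then apply maximum principles to the vector field derivatives, with piecewise defined barriers. We use none of their theorems.

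Here the relevant commutator is

$$[\nabla_\xi,\partial_y]=K\partial_y,\qquad K=\frac{u_{yy}-P'}{u^2},$$

where $\nabla_\xi$ is the derivative along streamlines. The interaction law says exactly that

$$\int_0^\infty K\,dy=-P.$$

This identity is used in two ways.

**On the plate**, $P'=u_{yy}|_{y=0}$. The identity is then a nonlocal boundary condition for $u_{yy}$, of the type studied by Feller [8], and it obeys a maximum principle. This lets us continue Lighthill's mode to a solution whose pressure decreases from $0$ to $-\infty$. The trailing edge may be placed at any station of this solution, so the edge pressure $-m$ is a free parameter.

**In the wake**, an integration by parts turns the identity into

$$R\,P'=Q+P,\qquad R>0,\qquad 0<Q\le \frac{C}{u(x,0)^2}.$$

A comparison argument gives $u(x,0)\ge A(x)-A(0)$ as long as $A$ increases. These two facts exclude reversed flow and provide two disjoint invariant regions. Small values of $m$ lead into one region and large values into the other. An intermediate value gives the solution.

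### 1.3. Existing literature

For the steady Prandtl equation with a given pressure, the classical theory is in Oleinik and Samokhin [18]. Separation was studied by Dalibard and Masmoudi [3], by Shen, Wang and Zhang [20], and recently in [7]. The papers [3, 20] use the maximum principle for $u_{yy}$ in von Mises variables, with $P'$ prescribed.

For the unsteady triple deck, well-posedness and ill-posedness results are in [12, 9, 5].

For the steady triple deck, the closest rigorous results concern small perturbations of Couette flow on an infinite wall, with the subsonic law. Iyer and Maekawa [11] proved local rigidity. Dong, Wang, Wu and Zhang [6] constructed solutions over small roughness in a strip of large finite height.

The trailing edge problem was solved numerically by Jobe and Burggraf [13] in the subsonic case and by Daniels [4] in the supersonic case. The picture of upstream free interactions, whose amplitude is selected by a downstream condition, comes from Lighthill [15], Neiland [17] and Stewartson and Williams [22]. Our shooting argument makes this selection rigorous for (1.1). We know of no earlier existence theorem for a trailing edge problem in triple-deck theory.

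Section 2 reduces Theorem 1.1 to a statement about the plate and a statement about the wake. Sections 3 and 4 give the commutator identities and the maximum principles. Sections 5 and 6 prove the two statements. The Appendix constructs the upstream solution. We use the classical Schauder theory for linear parabolic equations [14] throughout.

## 2. Reduction of Theorem 1.1

We write

$$p=-P,\quad g=P',\quad \omega=u_y,\quad r=u_{yy},\quad \psi=\int_0^yu\,dy',\quad B=\tfrac12u^2+P .$$

On the plate, $\tau=\omega|_{y=0}$. In the wake, $u_0=u|_{y=0}$. For a positive function $w(\psi)$, set

$$\mathcal D[w]=\int_0^\infty\big((2\psi)^{-1/2}-w^{-1/2}\big)\,d\psi .$$

The functional $\mathcal D$ is increasing, and $\mathcal D[2\psi+c^2]=c$ for $c\ge0$.

Consider, in the variables $(x,\psi)$, the system

$$
B_x=uB_{\psi\psi},\qquad u=\sqrt{2(B+p)},\qquad \mathcal D[u^2]=A,\qquad A'=p, \tag{2.1}
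$$

with $B-\psi\to0$ as $\psi\to\infty$. A solution gives a solution of the first and third lines of (1.1) through $y=\int_0^\psi d\psi'/u$ and $v=-\partial_x\psi(x,y)$. Here $\omega=B_\psi$ and $r=uB_{\psi\psi}$. The wake condition means that $B$ extends evenly in $\psi$.

**Theorem 2.1.** *There are $X_*<\infty$ and a smooth solution of (2.1) on $x<X_*$, with no-slip at $y=0$, such that $p'>0$, $p=e^{\kappa x}+O(e^{2\kappa x})$ as $x\to-\infty$, and $p\to\infty$ as $x\uparrow X_*$. Moreover*

$$
r\le0,\qquad 1\le\omega\le\tau,\qquad 1<\tau\le5(1+p),\qquad \psi-p\le B\le\psi,\qquad 0<A\le\sqrt{2p}.
$$

*For each $X<X_*$, $|B-\psi|+|r|\le C_Xe^{-\sqrt\psi}$ on $x\le X$.*

For $m>0$, let $B^m$, $A^m$ and $\Lambda=\Lambda_m$ be the values of $B$, $A$ and $\tau$ at the station where $p=m$. They depend continuously on $m$, with the supremum norm used for differences of the $B^m$. The function $W^m=B^m+m$ is concave, and

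$$
W^m(0)=0,\qquad 1\le (W^m)'\le\Lambda,\qquad \mathcal D[2W^m]=A^m. \tag{2.2}
$$

**Theorem 2.2.** *For some $m>0$, system (2.1) has a solution on $x\ge0$ which is even in $\psi$, smooth for $x>0$, and satisfies*

$$B(0,\psi)=B^m(|\psi|),\qquad p(0)=m,\qquad A(0)=A^m .$$

*The functions $B$ and $p$ are locally Hölder continuous in $x\ge0$, uniformly in $\psi$, and $|B-|\psi||\le C_Te^{-\sqrt{|\psi|}}$ for $x\le T$. Furthermore*

$$p>0,\qquad u_0\ge A-A^m,\qquad u\ge\tfrac12\sqrt{|\psi|},$$

*$P'$ is bounded below on $(0,1]$, and the asymptotics in Theorem 1.1(4) hold.*

*Proof of Theorem 1.1.* Translate the solution of Theorem 2.1 so that $p(0)=m$, and join it to the solution of Theorem 2.2. Then $P$ is continuous and $A\in C^1$. Since $u\ge\frac12\sqrt\psi$, the function $y(x,\psi)$ is continuous, and so is $u(x,y)$. On the plate, $0\le u-y\le A$. Properties 1–4 follow.

It remains to consider the line $x=0$. Since $P$ is continuous and $P'$ is bounded below on $(0,1]$, we have $P'\in L^1_{loc}$. For $\psi>0$ the coefficient $u$ in (2.1) is Hölder continuous across $x=0$. Hence $B$ is a classical solution there, and $r$ is bounded on $\{|x|\le1,\ \psi\ge\psi_0\}$ for each $\psi_0>0$. Therefore

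$$\frac vu=\partial_xy(x,\psi)=-A'+\int_\psi^\infty\frac{r-P'}{u^3}\,d\psi'$$

is locally integrable in $\{y>0\}$. As $u$ and $P$ are continuous, the equations $u_x+v_y=0$ and $(u^2+P)_x+(uv)_y=u_{yy}$ hold across $x=0$. ∎

## 3. Vector fields and the commutator $K$

Set

$$\nabla_\xi=\partial_x-\frac{\int_0^yu_x\,dy'}{u}\,\partial_y,\qquad \nabla_\psi=\frac1u\partial_y,\qquad \mathcal P=\nabla_\xi-u\nabla_\psi^2 .$$

These two fields commute, and they are $\partial_x$ and $\partial_\psi$ in (2.1). The momentum equation reads $\mathcal PB=0$, that is, $\nabla_\xi B=r$. Since $\partial_y=u\nabla_\psi$,

$$[\nabla_\xi,\partial_y]=K\partial_y,\qquad K=\frac{\nabla_\xi u}{u}=\frac{r-g}{u^2}.$$

Applying $\nabla_\xi$ to $r=u\nabla_\psi^2B$ gives

$$\mathcal Pr=Kr. \tag{3.1}$$

**Lemma 3.1.** *Suppose the first three relations in (2.1) hold, $K$ is locally bounded up to $\psi=0$, and $r$ is bounded, locally uniformly in $x$. Then*

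$$A'=\int_0^\infty K\,dy. \tag{3.2}$$

*In the wake, if $u_0>0$ and $0\le\omega\le\Lambda$ for $\psi\ge0$, this becomes*

$$
Rp'=A'-Q,\qquad R=\int_0^\infty\frac{d\psi}{u^3},\qquad Q=2\int_0^\infty\frac{\omega^2}{u^4}\,d\psi, \tag{3.3}
$$

*and*

$$0<Q\le\frac{\Lambda}{u_0^2},\qquad R\ge\frac1{\Lambda u_0}. \tag{3.4}$$

*Proof.* Differentiating $\mathcal D[u^2]=A$ gives $A'=\int u^{-2}\nabla_\xi u\,d\psi$, which is (3.2). In the wake $\omega|_{\psi=0}=0$ and $u_\psi=\omega/u$, so

$$\int_0^\infty \frac{r}{u^2}\,dy=\int_0^\infty\frac{\omega_\psi}{u^2}\,d\psi=Q .$$

This gives (3.3). For (3.4), use $\omega\,d\psi=u\,du$ and $\omega\le\Lambda$. ∎

## 4. Maximum principle in terms of the vector fields

If $f$ attains its maximum over $\{x\le x_1\}$ at a point with $\psi$ in the interior of the domain, then $\mathcal Pf\ge0$ at that point. We also need a version for unbounded domains.

**Lemma 4.1.** *Let $I$ be a closed interval, possibly unbounded, and let $0<u\le C(1+|\psi|)^{1/2}$ in its interior. Let $f\le C(1+|\psi|)$ be continuous on $[x_0,x_1]\times I$, with $f_x,f_{\psi\psi}$ continuous inside. Assume*

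$$\mathcal Pf\le k(x)f+h(x)\quad\text{wherever } f>0,$$

*where $k,h\ge0$ are continuous and integrable on $(x_0,x_1]$. If $N\ge0$ and $f\le N$ on $\{x=x_0\}$ and on $\partial I$, then*

$$f\le F(x):=e^{\int_{x_0}^xk}\Big(N+\int_{x_0}^xh\Big).$$

*Proof.* Choose $M$ with $M(1+\psi^2)>2u$. For $\delta>0$, the function $\bar f=F+\delta e^{Mx+\int_{x_0}^xk}(1+\psi^2)$ satisfies $\mathcal P\bar f>k\bar f+h$. It exceeds $f$ on the parabolic boundary and for large $|\psi|$. At a first contact point we would have $\mathcal P(f-\bar f)\ge0$, which is impossible. Let $\delta\to0$. ∎

### 4.1. The linear problem in the wake

Fix $m>0$. Let $\mathcal K_m$ be the set of even, $\Lambda$-Lipschitz functions $B(\psi)$ that are nondecreasing in $|\psi|$ and satisfy

$$B\ge|\psi|-m,\qquad B-B(0)\le W^m(|\psi|).$$

Such a function satisfies $B\le|\psi|+B(0)+m$. Constants below are locally uniform in $m$.

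**Lemma 4.2.** *Let $\hat u\ge\varepsilon>0$ be even and nondecreasing in $|\psi|$ on $[0,T]\times\mathbb R$. Suppose $\hat u^2$ is uniformly Lipschitz in $\psi$ and uniformly $C^{1/4}$ in $x$. Then*

$$B_x=\hat uB_{\psi\psi},\qquad B(0,\psi)=B^m(|\psi|)$$

*has a unique solution with $B-|\psi|$ bounded. It satisfies $B(x,\cdot)\in\mathcal K_m$, and $B(x,0)$ is nondecreasing. For $x'<x$ and $\ell>0$,*

$$
|B(x,\psi)-B(x',\psi)|\le2\Lambda\ell+4\Lambda\,\frac{x-x'}{\ell}\,\sup_{[x',x]}\hat u(\cdot,|\psi|+\ell). \tag{4.1}
$$

*Moreover*

$$
|B-|\psi||\le C_1e^{-\sqrt{|\psi|}},\qquad |B(x,\psi)-B(x',\psi)|\le C_1|x-x'|^{1/4}, \tag{4.2}
$$

$$|B_{\psi\psi}|\le C_2x^{-1/2}. \tag{4.3}$$

*The constant $C_1$ depends only on $m$, $T$ and $\sup\hat u^2/(1+|\psi|)$. The constant $C_2$ also depends on $\varepsilon$ and on the Lipschitz and Hölder bounds.*

*Proof.* Uniqueness follows from Lemma 4.1. For existence, truncate and mollify $\hat u$, preserving evenness and monotonicity. It suffices to prove the estimates for these coefficients, since interior Schauder estimates then allow passage to the limit.

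*Step 1. $B(x,\cdot)\in\mathcal K_m$.* The function $\omega=B_\psi$ is odd and solves $\omega_x=(\hat u\omega_\psi)_\psi$. Hence $0\le\omega\le\Lambda$ for $\psi\ge0$. Comparison with the solutions $\pm\psi-m$ gives $B\ge|\psi|-m$.

Since $B(x,\cdot)$ has its minimum at $0$, we have $B_x(x,0)\ge0$. Thus $f=B-B(x,0)-W^m$ satisfies, for $\psi>0$,

$$f_x-\hat uf_{\psi\psi}=-B_x(x,0)+\hat u\,(W^m)''\le0 .$$

It vanishes for $x=0$ and for $\psi=0$, so $f\le0$.

*Step 2. Proof of (4.1) and (4.2).* Let $\chi(\psi')=(1-|\psi'-\psi|/\ell)_+$. The total variation of $\chi\hat u$ is at most $4\hat u(x,|\psi|+\ell)$. Hence

$$\Big|\frac d{dx}\int\chi B\Big|=\Big|\int\omega\,(\chi\hat u)_\psi\Big|\le4\Lambda\,\hat u(x,|\psi|+\ell).$$

Together with $|B(x,\psi)-\ell^{-1}\int\chi B|\le\Lambda\ell$, this gives (4.1).

In particular $B(x,0)$ is bounded, and so is $B-|\psi|$. On $|\psi|\ge1$, compare $\pm(B-|\psi|)$ with $Ce^{Mx-\sqrt{|\psi|}}$ for large $C,M$. This gives the first bound in (4.2). Taking $\ell=|x-x'|^{1/2}$ in (4.1) gives the bound $C(1+|\psi|)^{1/4}|x-x'|^{1/2}$. Its geometric mean with the first bound gives the second.

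*Step 3. Proof of (4.3).* Given $(x_1,\psi_1)$, put $u_1=\hat u(x_1,\psi_1)$. Rescale the cylinder

$$x_1/2\le x\le x_1,\qquad |\psi-\psi_1|\le\sqrt{u_1x_1}$$

to unit size. The coefficient becomes $\hat u/u_1$, which has upper, lower and Hölder bounds independent of the point. The interior estimate applied to $B-B(x_1/2,\psi_1)$ gives $|B_{\psi\psi}|\le C\Lambda(u_1x_1)^{-1/2}$. ∎

The same interior estimate, applied to $B-|\psi|$, shows that $B_x$ and $B_{\psi\psi}$ decay faster than any power of $|\psi|$, locally uniformly in $x>0$.

### 4.2. A barrier function

Set

$$\phi(\psi)=\begin{cases}\frac13+\frac23|\psi|^{3/2},&|\psi|\le1,\\ |\psi|,&|\psi|\ge1.\end{cases}$$

Then $\phi\ge|\psi|$, with strict inequality for $|\psi|<1$. Hence $\mathcal D[2\phi]>0$.

**Lemma 4.3.** *If in addition $\hat u\ge\frac12\sqrt{|\psi|}$, then*

$$B(x,\psi)\ge\underline B:=x^{2/3}\phi(\psi/x^{2/3})-m. \tag{4.4}$$

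*Proof.* The inequality is already known for $|\psi|\ge x^{2/3}$. Suppose $\underline B-B$ has a positive maximum in $|\psi|<x^{2/3}$. It cannot lie on $\psi=0$, because $B$ is even and $C^2$ there while $\underline B$ grows like $|\psi|^{3/2}$. At any other point,

$$\underline B_x-\hat u\underline B_{\psi\psi}\le\big(\tfrac29-\tfrac14\big)x^{-1/3}<0,$$

which is also impossible at a maximum. ∎

## 5. Estimates on the plate

We prove Theorem 2.1 for the solution given by Proposition 7.1 in the Appendix. There $\omega$ is also regarded as a function of $s=u$.

*Step 1. $g<0$ and $r\le0$.* We have $g<0$ near $-\infty$. Suppose $g$ has a first zero $x_1$. Then $r=g\le0$ on the wall for $x\le x_1$. Apply Lemma 4.1 to (3.1) on $[x_0,x_1]$, with $k=Ce^{\kappa x}$ and $N=Ce^{\kappa x_0}$. Letting $x_0\to-\infty$ gives $r\le0$. By (3.2),

$$p(x_1)=\int_0^\infty\frac{r}{u^2}\,dy\le0 .$$

But $p(x_1)=-\int_{-\infty}^{x_1}g>0$. Hence $g<0$ everywhere, and the same argument gives $r\le0$ everywhere.

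Thus $\omega$ decreases from $\tau>1$ to $1$, and $u\ge\sqrt{2\psi}$. By (7.2), $0\le\psi-B\le p$, so $0<A\le\sqrt{2p}$. The decay in $\psi$ follows from (7.1) and (7.2).

*Step 2. Bounds for $r$ and $\tau$.* Fix $x$. By (7.1), $r$ attains its negative minimum $-M$ over $\{x'\le x\}$. Suppose this minimum is not attained on the wall. Then $r<g<0$ at a minimum point, so $\mathcal Pr=Kr>0$ there, which is impossible. Hence $g(x')=-M$ for some $x'\le x$.

At any station put $U=2\sqrt{1+p}$. By (7.2) and the monotonicity of $\omega$,

$$p=\int_0^\infty s\Big(1-\frac1\omega\Big)ds\ge\frac{U^2}2\Big(1-\frac1{\omega(U)}\Big).$$

So $\omega\le2$ for $s\ge U$. At the station $x'$ we have $K\ge0$, and (3.2) gives

$$
p\ge\int_{u\ge U}\frac{M-|r|}{u^2}\,dy\ge\frac M{2U}-\frac{\omega(U)-1}{U^2}\ge\frac M{2U}-\frac14 .
$$

Since $p$ is increasing,

$$\sup_y|r(x,\cdot)|\le4(1+p(x))^{3/2}. \tag{5.1}$$

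Finally $\tau^2=\omega(U)^2+2\int_0^U|r|\,ds\le4+16(1+p)^2$, so $\tau\le5(1+p)$.

*Step 3. The pressure is unbounded.* Since $A'=p\ge A^2/2$ and $A>0$, we have $X_*<\infty$. If $p$ were bounded, then $\tau$ and $r$ would be bounded by Step 2, contrary to Proposition 7.1. This proves Theorem 2.1. ∎

## 6. Estimates in the wake and shooting argument

### 6.1. The pressure as a function of the displacement

**Lemma 6.1.** *Let $B\in\mathcal K_m$ and $A>A^m$. There is a unique $p>-B(0)$ such that $u=\sqrt{2(B+p)}$ satisfies $\mathcal D[u^2]=A$. Moreover*

$$u_0\ge A-A^m,\qquad p\le m+\tfrac12A^2,\qquad u\ge\tfrac12\sqrt{|\psi|}. \tag{6.1}$$

*For two such triples, possibly with different $m$,*

$$|p_1-p_2|\le\sup|B_1-B_2|+C|A_1-A_2|, \tag{6.2}$$

*where $C$ depends only on an upper bound for $u_i^2/(1+|\psi|)$. In (6.2), one triple may also be $(B^m,A^m,m)$.*

*Proof.* Let $W=B-B(0)$. The map $c\mapsto\mathcal D[2W+c^2]$ is continuous and strictly increasing for $c>0$. Since $B\ge|\psi|-m$, it tends to infinity with $c$.

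The function $t^{-1/2}-(t+c^2)^{-1/2}$ decreases in $t$, and $W^m\ge\psi$. Therefore

$$\int_0^\infty\big((2W^m)^{-1/2}-(2W^m+c^2)^{-1/2}\big)d\psi\le c. \tag{6.3}$$

Since $W\le W^m$, it follows that $\mathcal D[2W+c^2]\le A^m+c$. This proves existence and uniqueness of $c=u_0$, and the first bound in (6.1).

If $p>m$, then $u^2\ge2\psi+2(p-m)$, so $A\ge\sqrt{2(p-m)}$. This is the second bound.

For the third, use $A\ge A^m$, $u^2\le2W^m+u_0^2$ and (6.3). For $\psi>0$,

$$
\frac\psi{u(\psi)}\le\int_0^\psi\frac{d\psi'}u\le\int_0^\psi\frac{d\psi'}{\sqrt{2W^m}}+\int_\psi^\infty\Big(\frac1{\sqrt{2W^m}}-\frac1u\Big)d\psi'\le\sqrt{2\psi}+u_0 .
$$

As $u_0\le u(\psi)$ and $\sqrt2+\frac12<2$, we get $u\ge\frac12\sqrt\psi$.

Finally,

$$A_1-A_2=\int_0^\infty\frac{2\,(B_1-B_2+p_1-p_2)}{u_1u_2(u_1+u_2)}\,d\psi .$$

The weight is positive and integrable, and its integral is bounded below. This gives (6.2). ∎

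### 6.2. The approximate problem

For $0<\varepsilon\le1$, write $A=A^m+a$ and consider

$$
\left\{\begin{aligned}
&B_x=uB_{\psi\psi},\qquad u=\sqrt{2(B+p)},\qquad \mathcal D[u^2]=A^m+a,\\
&a'=\min\{p_+,\,2\Lambda a^{-2}\},\\
&B(0,\psi)=B^m(|\psi|),\qquad a(0)=\varepsilon .
\end{aligned}\right.\tag{6.4}
$$

The parameter $\varepsilon$ keeps the equation nondegenerate at the edge. We will choose $m$ so that the truncation in the second line is inactive.

**Proposition 6.2.** *Problem (6.4) has a solution on $x\ge0$ with $B(x,\cdot)\in\mathcal K_m$. For fixed $\varepsilon$, the functions $a$ and $p$ depend continuously on $m$, locally uniformly in $x$. The bounds (4.2) hold uniformly in $\varepsilon$. Also (4.4) and (6.1) hold, and (3.3)–(3.4) hold for $x>0$. With $\beta(x)=B(x,0)+m$, for every $\ell>0$,*

$$
a^3\le1+6\Lambda x,\qquad \beta\le2\Lambda\ell+\frac{4\Lambda x}{\ell}\big(2\beta+2\Lambda\ell+A^2\big)^{1/2}. \tag{6.5}
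$$

*Proof.* Fix $T$. Let $\mathcal X$ be the set of functions $\hat B$ on $[0,T]\times\mathbb R$ with

$$\hat B(x,\cdot)\in\mathcal K_m,\qquad \hat B(x,0)+m\le b,\qquad |\hat B(x,\psi)-\hat B(x',\psi)|\le C_1|x-x'|^{1/4}.$$

The constants $b$ and $C_1$ are chosen below. This set is complete for the supremum metric.

Given $\hat B\in\mathcal X$, define $\hat p(x,a)$ by Lemma 6.1 and solve the equation for $a$ in (6.4). By (6.2) its right-hand side is Lipschitz in $a\ge\varepsilon$. The solution is nondecreasing, and $a^3\le1+6\Lambda x$. By (6.1), $\hat u=\sqrt{2(\hat B+\hat p)}$ satisfies

$$\varepsilon^2\le\hat u^2\le2(\hat B+m)+A^2\le2b+2\Lambda|\psi|+C_T .$$

By (6.2), $\hat u$ satisfies all hypotheses of Lemma 4.2. Let $B$ be the corresponding solution. Taking $\ell=1$ in (4.1) gives

$$B(x,0)+m\le2\Lambda+4\Lambda T(2b+2\Lambda+C_T)^{1/2}\le b$$

for large $b$. We then choose $C_1$ from (4.2). Thus $\hat B\mapsto B$ maps $\mathcal X$ into itself, and $b,C_1$ do not depend on $\varepsilon$.

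For two elements of $\mathcal X$, let $d(x)=\sup_{x'\le x}\sup_\psi|\hat B_1-\hat B_2|$. By (6.2) and Gronwall's inequality, $|\hat u_1-\hat u_2|\le C_\varepsilon d(x)$. The difference of the images solves

$$(\partial_x-\hat u_1\partial_\psi^2)(B_1-B_2)=(\hat u_1-\hat u_2)\,\partial_\psi^2B_2 .$$

Lemma 4.1 and (4.3) give

$$\sup_\psi|B_1-B_2|(x)\le C_\varepsilon\int_0^xt^{-1/2}d(t)\,dt .$$

So an iterate of the map is a contraction. The same estimate, with the differences of the data $B^m,A^m,\Lambda_m$ added, proves continuity in $m$. It also shows that solutions for different $T$ agree.

For $x>0$, the implicit function theorem applied to $\mathcal D[u^2]=A$ shows that $p\in C^1$. Hence Lemma 3.1 applies. Lemma 4.3 gives (4.4). The second bound in (6.5) is (4.1) with $x'=\psi=0$, since $\beta$ and $A$ are nondecreasing. ∎

### 6.3. Shooting

**Proposition 6.3.** *There are $0<m_1<m_2$ and $\varepsilon_1>0$ with the following property. For each $\varepsilon\le\varepsilon_1$, some $m_\varepsilon\in(m_1,m_2)$ gives a solution of (6.4) with*

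$$0<p\le\Lambda a^{-2}\quad\text{for all }x\ge0. \tag{6.6}$$

*In particular $A'=p$.*

*Proof.* Set

$$\mathcal C=\{m:\ p\le0\text{ for some }x\},\qquad \mathcal E=\{m:\ pa^2>\Lambda\text{ for some }x\}.$$

*Step 1. These sets are open and disjoint.* Note that $p(0)=m+u_0(0)^2/2>0$. By (3.3), (3.4) and (6.1), for $x>0$,

$$Rp'=a'-Q,\qquad 0<Q\le\Lambda a^{-2}.$$

Where $p\le0$, we have $a'=0$ and $p'<0$. So $p$ becomes negative and stays negative.

Where $pa^2>\Lambda$, we have $a'>\Lambda a^{-2}\ge Q$. So $p$ and $a$ both increase, and the inequality persists.

The two sets are therefore disjoint. They are open by continuity in $m$.

*Step 2. Small $m$ lies in $\mathcal C$.* We have $A(0)\le\sqrt{2m}+\varepsilon$ and $A'\le m+A^2/2$. Hence $A(1)\to0$ as $m,\varepsilon\to0$. If $m\notin\mathcal C$ and $m<1/3$, then $p(1)>0$, and (4.4) gives

$$A(1)\ge\mathcal D[2\phi-2m].$$

The right-hand side tends to $\mathcal D[2\phi]>0$ as $m\to0$. So there are $m_1<1$ and $\varepsilon_1$ with $m_1\in\mathcal C$ for all $\varepsilon\le\varepsilon_1$.

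*Step 3. Large $m$ lies in $\mathcal E$.* Let $m\ge1$ and $m\notin\mathcal E$, so that $a'=p_+$. Put $\theta=10^{-5}$ and $x_1=\theta m^{-1/2}$. By Theorem 2.1, $\Lambda\le10m$. On $[0,x_1]$, (6.5) gives $A\le4\sqrt m$. With $\ell=1/100$ it also gives

$$\frac\beta m\le\frac15+4000\,\theta\Big(\frac{2\beta}m+17\Big)^{1/2}.$$

Thus $\beta\le m/2$, and

$$p=\tfrac12u_0^2+m-\beta\ge m/2\quad\text{on }[0,x_1].$$

Consequently $a(x_1)\ge\theta\sqrt m/2$, and $pa^2\ge\theta^2m^2/8$ at $x_1$. For large $m$ this exceeds $10m$, a contradiction. So some $m_2>1$, independent of $\varepsilon$, lies in $\mathcal E$.

The connected interval $[m_1,m_2]$ cannot be the union of its intersections with $\mathcal C$ and $\mathcal E$. Any remaining point satisfies (6.6). ∎

### 6.4. Proof of Theorem 2.2

*Step 1. The limit $\varepsilon\to0$.* Pass to a subsequence with $m_\varepsilon\to m\in[m_1,m_2]$. By (4.2), (6.1) and (6.5), we may assume that $B_\varepsilon$ and $A_\varepsilon$ converge uniformly on each set $\{0\le x\le T\}$. By (6.2), so does $p_\varepsilon$, and the limit $p$ is locally Hölder continuous. Comparing with the plate profile in (6.2) gives $|p_\varepsilon(0)-m_\varepsilon|\le C\varepsilon$. Hence $p(0)=m$.

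The limit satisfies $A'=p\ge0$ and $p(0)>0$, so $a=A-A^m>0$ for $x>0$. The estimates (4.1), (4.2), (4.4), (6.1), (6.5) and the upper bound in (6.6) pass to the limit. So does $\mathcal D[u^2]=A$, by dominated convergence and $u\ge\frac12\sqrt{|\psi|}$.

Since $u\ge a$, interior estimates show that $B$ is a classical solution for $x>0$. Lemma 3.1 gives

$$p'=\frac{p-Q}{R}. \tag{6.7}$$

The quantities $Q$ and $R$ involve only $B$, $B_\psi$ and $p$, and the derivatives of $B-|\psi|$ decay rapidly. Alternating (6.7) with Schauder estimates therefore proves smoothness for $x>0$.

A zero of $p$ would have $p'<0$, so $p>0$. Also $P'\ge-p/R\ge-\Lambda pu_0$, which is bounded below on $(0,1]$.

*Step 2. Bounds for large $x$.* By (6.5) with $\ell=(1+x)^{2/3}$,

$$A\le C(1+x)^{1/3},\qquad \beta\le C(1+x)^{2/3}.$$

By (4.4) and $p>0$, for large $x$,

$$u_0^2\ge\tfrac23x^{2/3}-2m,\qquad A\ge x^{1/3}\mathcal D[2\phi-2mx^{-2/3}]\ge cx^{1/3}.$$

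Using (6.6), (3.4) and $u\ge\max\{u_0,\frac12\sqrt\psi\}$, we obtain for large $x$

$$
u_0\asymp x^{1/3},\qquad R\asymp x^{-1/3},\qquad p+Q\le Cx^{-2/3},\qquad |p'|\le Cx^{-1/3}. \tag{6.8}
$$

*Step 3. Convergence to Goldstein's wake.* Set

$$B_\lambda(x,\psi)=\lambda^{-2}B(\lambda^3x,\lambda^2\psi),\qquad p_\lambda(x)=\lambda^{-2}p(\lambda^3x).$$

Then $\partial_xB_\lambda=\sqrt{2(B_\lambda+p_\lambda)}\,\partial_\psi^2B_\lambda$, and $p_\lambda\to0$ uniformly as $\lambda\to\infty$. On compact subsets of $\{x>0\}$, the coefficient is bounded above and below and is uniformly Hölder continuous. This follows from (6.8), the Lipschitz bound in $\psi$, and the scale invariant estimate (4.1).

By interior estimates, every sequence $\lambda\to\infty$ has a subsequence along which $B_\lambda\to U^2/2$ locally, together with its first two $\psi$ derivatives. The limit is positive for $x>0$ and satisfies

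$$U_x=\tfrac12(U^2)_{\psi\psi},\qquad 2x^{2/3}\phi(\psi/x^{2/3})\le U^2\le2|\psi|+Cx^{2/3}.$$

In particular $U(0,\psi)=\sqrt{2|\psi|}$.

We use the uniqueness theorem of Bénilan, Crandall and Pierre [2]: a continuous nonnegative distributional solution of this porous medium equation on $[0,T]\times\mathbb R$, with $U\le C(1+\psi^2)$, is determined by its initial values.

Hence the whole family converges, and the limit is self-similar: $U=x^{1/3}F(\psi/x^{2/3})$. In the variables $(x,y)$ it is the solution of (1.2), with

$$A_G=\mathcal D[F^2]\ge\mathcal D[2\phi]>0.$$

This proves the convergence of $u$. Dominated convergence gives

$$x^{-1/3}A\to A_G,\qquad x^{2/3}Q\to Q_G:=2\int_0^\infty\frac{F'^2}{F^2}\,d\psi .$$

*Step 4. The pressure.* The function $\pi=x^{2/3}p$ is bounded for $x\ge1$, and by (6.7),

$$\pi'=\frac{2\pi}{3x}+\frac{\pi-x^{2/3}Q}{R},\qquad \frac1R\ge cx^{1/3}.$$

Fix $\delta>0$. If $|\pi-Q_G|\ge\delta$ at a sufficiently large $x$, then $|\pi-Q_G|$ increases from there at a rate of at least $c\delta x^{1/3}/2$. This contradicts boundedness. Thus $\pi\to Q_G$. Integrating $A'=p$ gives $A_G=3Q_G$, which completes the proof. ∎

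## 7. Appendix

We construct the upstream solution. In this section $s=u$ is the independent variable (Crocco's variable), and $\partial_x$ is taken at fixed $s$.

**Proposition 7.1.** *There are $X_*\le\infty$ and a smooth no-slip solution of (2.1) on $x<X_*$, with $\omega>0$ and $g=-\kappa e^{\kappa x}+O(e^{2\kappa x})$ as $x\to-\infty$. For $x\le X<X_*$,*

$$|K|\le C_Xe^{\kappa x},\qquad |\omega-1|+|r|\le C_Xe^{\kappa x-u}, \tag{7.1}$$

*and*

$$\psi-B=\int_u^\infty s\Big(1-\frac1\omega\Big)ds. \tag{7.2}$$

*If $X_*<\infty$ and $r\le0$, then $\tau+\sup_y|r|$ is unbounded as $x\uparrow X_*$.*

### 7.1. Variational form

The unknown is $\rho=\omega_s$. It determines

$$\omega=1-\int_s^\infty\rho,\qquad \tau=\omega|_{s=0},\qquad g=\tau\rho|_{s=0},\qquad P=\int_{-\infty}^xg .$$

The equations are

$$
s\omega_x=J:=\omega^2\rho_s+g\rho,\qquad \int_0^\infty\frac{J}{s\omega^2}\,ds=-P. \tag{7.3}
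$$

The second relation is $A'=-P$, with $A=\int_0^\infty(1-1/\omega)\,ds$.

Differentiate $\omega_x=J/s$ in $s$ and multiply by $s\varphi(s)$. Using the second relation to remove the singular part of $\varphi/s$, we get

$$
\int s\rho_x\varphi+\int J\,T\varphi=\tau^2P\varphi(0), \tag{7.4}
$$

where

$$T\varphi=\varphi_s+\frac{\varphi-\varphi(0)}s+k\varphi(0),\qquad k=\frac{\omega+\tau}{\omega^2}\cdot\frac{\omega-\tau}{s}.$$

Define the norms

$$\|f\|^2=\int e^{2s}f^2,\qquad |f|_H^2=\int se^{2s}f^2,\qquad \|f\|_V^2=|f|_H^2+\|f_s\|^2,$$

and the corresponding spaces $V\subset H\subset V'$. No boundary condition is imposed in $V$. We use Hardy's inequality $\|(f-f(0))/s\|_{L^2}\le2\|f_s\|_{L^2}$ and, for $0<\ell\le1$,

$$
\begin{gathered}
\sup e^s|f|\le C|f|_H^{1/3}\|f\|_V^{2/3},\qquad \|f\|\le C|f|_H^{2/3}\|f\|_V^{1/3},\\
\|f\|_{L^1}\le C\ell\|f\|_V+C\sqrt{\log(e/\ell)}\,|f|_H .
\end{gathered}\tag{7.5}
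$$

To prove these, let $\tilde f=e^sf$ and $N=\sup|\tilde f|$. Integration by parts gives $\|f\|\le\|f_s\|$, so $\|\tilde f_s\|_{L^2}\le2\|f_s\|$. Then $|\tilde f|\ge N/2$ on an interval of length $N^2/(4\|\tilde f_s\|_{L^2}^2)$, which gives the first inequality. The other two follow by splitting the integrals at a point.

Let $\mathcal O=\{\rho\in V:\inf\omega>0\}$, which is open and convex. For $\rho\in\mathcal O$ set

$$\langle\mathcal S(\rho)\sigma,f\rangle=\int(\omega^2\sigma_s+g\sigma)\,T(e^{2s}f)\,ds,\qquad \mathcal M(\rho)=\mathcal S(\rho)\rho .$$

By Hardy's inequality, $\mathcal M:\mathcal O\to V'$ is smooth. Its derivatives are bounded on sets where $\|\rho\|_V$ and $1/\omega$ are bounded. With $\langle\delta,f\rangle=f(0)$, equation (7.4) reads

$$\mathcal N(\rho):=\rho_x+\mathcal M(\rho)-\tau^2P\,\delta=0\quad\text{in }V'.$$

**Lemma 7.2.** *Suppose $M^{-1}\le\omega\le M$ and $\sup|\rho|+\|\rho\|_{L^2}\le M$. Then*

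$$\langle\mathcal S(\rho)\sigma,\sigma\rangle\ge c\|\sigma\|_V^2-C|\sigma|_H^2. \tag{7.6}$$

*If also $\|\rho\|\le M$, then with $n=e+\|\rho\|_V$,*

$$\langle\mathcal M'(\rho)\sigma,\sigma\rangle\ge c\|\sigma\|_V^2-Cn^2\log n\,|\sigma|_H^2. \tag{7.7}$$

*The constants depend only on $M$.*

*Proof.* Write $\sigma_0=\sigma(0)$. We have $\|k\|_{L^2}\le C$ and

$$T(e^{2s}\sigma)=e^{2s}\sigma_s+\frac{\sigma-\sigma_0}s+O(e^{2s}|\sigma|)+k\sigma_0 .$$

The singular term has a favourable sign up to lower order:

$$
\int\omega^2\sigma_s\frac{\sigma-\sigma_0}s=\frac12\int(\sigma-\sigma_0)^2\Big(\frac{\omega^2}{s^2}-\frac{2\omega\rho}s\Big)\ge-\frac12\int(\sigma-\sigma_0)^2\rho^2\ge-C\sup|\sigma|^2 .
$$

Apart from $\int\omega^2e^{2s}\sigma_s^2$, all other terms are bounded by $C\|\sigma\|_V(\|\sigma\|+\sup|\sigma|)$. Now (7.5) gives (7.6).

Let a dot denote variation in the direction $\sigma$. Then

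$$\langle(\mathcal M'(\rho)-\mathcal S(\rho))\sigma,\sigma\rangle=\int(2\omega\dot\omega\rho_s+\dot g\rho)\,T(e^{2s}\sigma)+\sigma_0\int J\dot k .$$

Here

$$|\dot\omega|\le\|\sigma\|_{L^1},\qquad |\dot g|\le C(\|\sigma\|_{L^1}+|\sigma_0|),\qquad \|\dot k\|_{L^2}\le C(\|\sigma\|_{L^1}+\|\sigma\|_{L^2}).$$

By (7.5), $|\sigma_0|\,\|\sigma\|_{L^2}\le C|\sigma|_H\|\sigma\|_V$. So the right-hand side is bounded by

$$C\|\sigma\|_V\big(n\|\sigma\|_{L^1}+n|\sigma|_H+|\sigma_0|\big).$$

Apply (7.5) with $\ell$ a small multiple of $1/n$. This gives (7.7). ∎

### 7.2. The linearized operator

For $\mu>0$ define, on $x<0$,

$$\mathbb E_\mu=e^{\mu x}\big(H^1(V)\cap H^2(V')\big),\qquad \mathbb F_\mu=e^{\mu x}H^1(V').$$

Fix $\gamma=3\kappa/2$. The linearization of $\mathcal N$ at zero is

$$\mathcal L\sigma=\sigma_x+\mathcal S(0)\sigma-\Big(\int_{-\infty}^x\sigma|_{s=0}\Big)\delta .$$

The remainder $\mathcal N-\mathcal L$ vanishes to second order, and $H^1$ in $x$ is an algebra. So it maps the $\mathcal O$-valued elements of $\mathbb E_{\gamma/2}$ smoothly into $\mathbb F_\gamma$.

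**Lemma 7.3.** *Let $\rho\in\mathbb E_{\gamma/2}$ take values in $\mathcal O$ for $x\le0$. Then $\mathcal N'(\rho):\mathbb E_\gamma\to\mathbb F_\gamma$ is an isomorphism. Two such solutions of $\mathcal N=0$ coincide if their difference lies in $\mathbb E_\gamma$.*

*Proof.* *Step 1. The case $\rho=0$.* Let $\operatorname{Re}\lambda\ge\kappa$ and $(\lambda+\mathcal S(0))\sigma=F$. Testing with $e^{-2s}\bar\sigma$ gives

$$\kappa\int s|\sigma|^2+\int|\sigma_s|^2\le C\|F\|_{V'}^2 .$$

Testing with $\bar\sigma$ gives

$$\kappa|\sigma|_H^2+\tfrac12\|\sigma_s\|^2\le C\|\sigma\|^2+\|F\|_{V'}\|\sigma\|_V .$$

For large $s$, the term $C\|\sigma\|^2$ is absorbed by $\kappa|\sigma|_H^2$. For bounded $s$ it is controlled by the first estimate. Hence $\|\sigma\|_V\le C\|F\|_{V'}$ uniformly in $\lambda$. By Lax–Milgram for large $\lambda$ and the method of continuity, the inverse $\mathcal R_\lambda$ exists throughout this half-plane.

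Using $\mathrm{Ai}''(t)=t\,\mathrm{Ai}(t)$ and $\int_0^\infty\mathrm{Ai}=1/3$, an integration by parts gives

$$\mathcal R_\lambda\delta=\Gamma_\lambda:=-3\lambda^{-1/3}\mathrm{Ai}'(\lambda^{1/3}s),\qquad \Gamma_\lambda(0)=\kappa^{4/3}\lambda^{-1/3}.$$

In particular $\mathcal L(e^{\kappa x}\Gamma_\kappa)=0$ and $\Gamma_\kappa(0)=\kappa$.

After Laplace transform in $x$, the inverse of $\mathcal L$ is

$$F\mapsto\mathcal R_\lambda F+\frac{\lambda^{-1}(\mathcal R_\lambda F)(0)}{1-(\kappa/\lambda)^{4/3}}\,\Gamma_\lambda .$$

It is holomorphic and uniformly bounded from $V'$ to $V$ for $\operatorname{Re}\lambda\ge\gamma$. By the Plancherel and Paley–Wiener theorems, $\mathcal L$ is an isomorphism on the whole line with causal inverse. Hence it is an isomorphism on every half-line $(-\infty,X)$, with bounds independent of $X$.

*Step 2. General $\rho$.* By the method of continuity, it suffices to prove

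$$\|\sigma\|_{\mathbb E_\gamma}\le C\|\mathcal N'(t\rho)\sigma\|_{\mathbb F_\gamma}\quad\text{uniformly for }0\le t\le1.$$

On $(-\infty,X_0)$, the norm of $\mathcal N'(t\rho)-\mathcal L$ tends to zero as $X_0\to-\infty$. Step 1 gives the bound there, including bounds for $\sigma(X_0)$ and $\sigma_x(X_0)$ in $H$.

On $[X_0,0]$, test the equation with $\sigma$ and its $x$ derivative with $\sigma_x$, and use (7.7). The pressure terms involve only $\sigma|_{s=0}$, $\int\sigma\,ds$, $\int\sigma_x\,ds$ and primitives in $x$ of the first two. They are controlled by (7.5).

The remaining term is $\mathcal M''(t\rho)[t\rho_x,\sigma]$, whose $V'$ norm is at most $C\|\rho_x\|_V\|\sigma\|_V$. Since $\|\rho_x\|_V\in L^2$, it is absorbed by means of

$$\|\sigma\|_{L^\infty V}\le\eta\|\sigma_x\|_{L^2V}+C_\eta\|\sigma\|_{L^2V}.$$

Gronwall's inequality gives the $H^1(V)$ bound, and the equation gives the $H^2(V')$ bound.

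The same estimate holds for the average of $\mathcal N'$ over the segment joining two solutions. This proves the last assertion. ∎

### 7.3. Proof of Proposition 7.1

*Step 1. Construction.* Let $Z$ be the set of $z\in\mathbb R$ for which $\mathcal N=0$ has an $\mathcal O$-valued solution on $x\le0$ of the form

$$\rho^z=-ze^{\kappa x}\Gamma_\kappa+\tilde\rho^z,\qquad \tilde\rho^z\in\mathbb E_\gamma .$$

By Lemma 7.3 and the implicit function theorem, $Z$ is open and contains $0$. Also $\tilde\rho^z$ is unique, smooth in $z$, and $O(z^2)$ near $0$.

We convert smoothness in $z$ into smoothness in $x$, as in Angenent's parameter trick [1]. For $h\ge0$, uniqueness gives $\rho^z(x-h)=\rho^{ze^{-\kappa h}}(x)$. Hence $Z\cap[0,\infty)=[0,e^{\kappa X_*})$ for some $X_*\le\infty$. With $\Phi(z)=\rho^z(0)$, the function

$$\rho(x)=\Phi(e^{\kappa x})$$

solves $\mathcal N=0$ on $x<X_*$. It is smooth with values in $V$, and

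$$\rho=-e^{\kappa x}\Gamma_\kappa+O(e^{2\kappa x})$$

as $x\to-\infty$, together with all its $x$ derivatives.

*Step 2. Return to the original variables.* Test functions supported in $s>0$ give $(\omega_x-J/s)_s=0$. Decay at infinity then gives $J=s\omega_x$. A test function with $\varphi(0)\ne0$ gives the second relation in (7.3). By induction, the identity $\omega^2\rho_s=s\omega_x-g\rho$ shows that $\rho$ is smooth up to $s=0$.

Set $y=\int_0^sds'/\omega$ and $\psi=\int_0^ss'\,ds'/\omega$. Integrating (7.3) from the wall gives

$$\partial_x\psi=-\int_0^s\frac{s'\omega_x}{\omega^2}\,ds'=\frac g\omega-\rho. \tag{7.8}$$

Since $r=\omega\rho$, this is the momentum equation $u\nabla_\xi u=r-g$. It also shows that $|K|\le C\sup|\omega_x|$. Together with (7.5), this gives (7.1).

Letting $s\to\infty$ in (7.8) and integrating in $x$ gives $P=\int_0^\infty s(1/\omega-1)\,ds$. This is equivalent to (7.2). In particular $B-\psi\to0$ and $\mathcal D[u^2]=A$.

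*Step 3. Continuation.* Suppose that $X_*<\infty$, $r\le0$, and $\tau$ and $r$ are bounded. Then $1\le\omega\le C$, $|\rho|\le C$ and $\|\rho\|_{L^1}=\tau-1\le C$. Also $g$ and $P$ are bounded.

Work on $[X_*-1,X_*)$. Testing with $\rho$ and using (7.6) shows that $|\rho|_H$ is bounded and that $n=e+\|\rho\|_V\in L^2$. Hence $\|\rho\|$ is bounded, and (7.7) applies.

The function $\sigma=\rho_x$ satisfies

$$\sigma_x+\mathcal M'(\rho)\sigma=\Big(\tau^2g-2\tau P\int_0^\infty\sigma\,ds\Big)\delta .$$

For a small $c>0$ put

$$Y(x)=e+|\sigma|_H^2+c\int_{X_*-1}^x\|\sigma\|_V^2 .$$

Then $n\le CY^{1/2}$. By (7.5) and (7.7),

$$Y'\le Cn^2\,Y\log Y .$$

Since $n^2$ is integrable, $Y$ is bounded. Thus $\rho\in H^1((X_*-1,X_*);V)$, and the equation gives $\rho_{xx}\in L^2(V')$. After translation this means $e^{\kappa X_*}\in Z$, contrary to the definition of $X_*$. ∎
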